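# The Hilbert scheme of smooth curves on a homogeneous variety and the space of symplectic surfaces

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $X=G/P$ be a complex rational homogeneous variety of dimension $n$. A class $\beta\in H_2(X,\mathbf Z)$ is given by its degrees $d_i$ on the fundamental line bundles, and we put $d(\beta)=\min_i d_i$. Let $\mathbf{Hilb}_{g,\beta}(X)$ be the Hilbert scheme of smooth connected curves of genus $g$ and class $\beta$ in $X$.

N. Perrin [P] proved that this scheme is irreducible and non-empty when $g=0$, $d(\beta)>0$ and $n\ge3$. The irreducibility was also obtained by J. F. Thomsen [T] and by B. Kim and R. Pandharipande [KP]. In positive genus, [P] records only partial results. Topologically, these statements concern $H_0$. In this article we identify the integral homology of the Hilbert scheme, in every genus, up to a degree that grows linearly with $d(\beta)$.

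Fix a Kähler form $\omega$ on $X$. Let $\mathbf{Symp}_{g,\beta}(X)$ be the space of closed connected embedded symplectic surfaces of genus $g$ and class $\beta$, with the $C^\infty$ topology. It contains the complex points of the Hilbert scheme.

**Theorem 1.** *Suppose $n\ge3$. There is a constant $c$, depending only on $X$, such that the inclusion induces an isomorphism*
$$H_i(\mathbf{Hilb}_{g,\beta}(X),\mathbf Z)\longrightarrow H_i(\mathbf{Symp}_{g,\beta}(X),\mathbf Z)$$
*whenever $d(\beta)\ge c\,(g+i+1)$.*

Symplectic embeddings of codimension at least four satisfy Gromov's h-principle [Gr, 3.4.2]. The theorem therefore reduces this part of the homology of the Hilbert scheme to differential topology. In the other direction, it says that low-dimensional cycles of symplectic surfaces are homologous to cycles of algebraic curves. This is a homological version, for families and in higher dimension, of the symplectic isotopy problem (see [ST] for $\mathbf P^2$). To my knowledge it is new even for $\mathbf P^3$.

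The same proof applies to a fixed curve, which need not be general.

**Theorem 2.** *Let $C$ be a smooth projective curve of genus $g$. Under the same hypotheses, the following inclusions of spaces of maps $C\to X$ of class $\beta$ induce isomorphisms on $H_i(-,\mathbf Z)$:*

*(i) holomorphic maps in continuous maps;*

*(ii) holomorphic immersions in symplectic immersions;*

*(iii) holomorphic embeddings in symplectic embeddings.*

Here a smooth map $f$ is called a symplectic immersion if $f^*\omega>0$.

Statements of type (i) go back to G. Segal [S]. They were extended to Grassmannians and flag manifolds in [Ki], [BHMM] and [Hu]. The main point here is (iii). The usual stabilisation, which attaches a rational curve, creates double points in families, so it is not available for embeddings. Our argument keeps $\beta$ fixed throughout.

In the first part we prove (i) with arbitrary open conditions on the $1$-jets at finitely many moving points. We regard a map as a section of the trivial $X$-bundle and show that the low-degree homology of the space of sections does not change when the bundle is deformed. This uses estimates in the style of G. Harder [Ha] and the gauge theory of [AB]. It also uses Drinfeld's compactification, with a local acyclicity argument modelled on those of [BG].

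In the second part we remove the critical points, and then the double points. The tool is a variant of Vassiliev's simplicial resolutions [V], truncated as in [M]. A. Aumonier [A] used such resolutions to prove a homological h-principle for jet conditions in linear systems.

We make no claim about homotopy groups, and we do not compute $c$.

**Conventions.** The letter $c$ and the symbol $O(\ )$ refer to constants depending only on $X$. Homology has coefficients in an arbitrary field $\Bbbk$. A map is *$N$-acyclic* if its relative homology vanishes in degrees $\le N$. If this holds for all fields, the integral relative homology vanishes in degrees $<N$, so fields suffice. By Mayer–Vietoris, a map is $N$-acyclic if it is so over each member of an open cover that is closed under finite intersections.

# HOLOMORPHIC MAPS WITH CONDITIONS AT FINITELY MANY POINTS

We take $G$ semisimple and simply connected. Let $B\subset P$ be a Borel subgroup, with Lie algebra $\mathfrak b$, nilradical $\mathfrak n$ and set of roots $R^+$. We write $\alpha_i$ for the simple roots, $\varpi_i$ for the fundamental weights, and $\rho=\sum\varpi_i$. Let $w_P$ be the longest element of the Weyl group of the Levi factor of $P$, and let $I$ index the simple roots outside this factor. Then $X\subset\prod_{i\in I}\mathbf P(V_i)$, where $V_i$ has highest weight $\varpi_i$.

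Let $E$ be a $G$-bundle on a curve $C$ of genus $g$. A section $\sigma$ of $E/P$ determines line subbundles $\mathcal L_i\subset E\times^GV_i$. Its class $\beta$ is defined by $d_i=-\deg\mathcal L_i$. Let $\Theta_\sigma$ be the pull-back of the vertical tangent bundle. It is a quotient of $\operatorname{ad}E$, and
$$e(\beta):=\chi(\Theta_\sigma)=\sum_{i\in I}\langle\rho+w_P\rho,\alpha_i^\vee\rangle\,d_i+n(1-g).$$
The coefficient of each $d_i$ is at least $2$. The pairs $(E,\sigma)$ form the smooth stack $\mathrm{Bun}_P^\beta$, of dimension $e(\beta)+(g-1)\dim G$.

**Definition.** The section $\sigma$ is *$k$-free* if $H^1(\Theta_\sigma(-D))=0$ for every effective divisor $D$ of degree $k$.

This is an open condition. The map $\mathrm{Bun}_P^\beta\to\mathrm{Bun}_G$ is smooth where it holds.

## 1. Sections that are not free

The degree $\lambda$ of a $B$-bundle $F$ is defined by $\langle\chi,\lambda\rangle=\deg(F\times^B\mathbf C_\chi)$. The stack of $B$-bundles of degree $\lambda$ is of finite type, and has dimension $(g-1)\dim B-\langle2\rho,\lambda\rangle$.

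**Lemma 1.** *Let $D$ be effective of degree $k$, and let $\eta\in H^0(\operatorname{ad}E\otimes K_C(D))$ be nilpotent, possibly zero. There is a $B$-reduction $F$ of $E$ such that $\eta$ takes values in $\mathfrak n_F$ and $\langle\alpha,\lambda\rangle\ge-2g-k$ for every simple root $\alpha$.*

*Proof.* The bundle $E$ is trivial over $\mathbf C(C)$. By Jacobson–Morozov, $\eta$ lies in the nilradical of a Borel subalgebra defined over that field. This gives a reduction with the first property. The integer $\langle2\rho,\lambda\rangle=\deg\mathfrak b_F$ is bounded above, and we choose such a reduction for which it is maximal.

Let $\alpha$ be simple. If the $\alpha$-component of $\eta$ is non-zero, then $\langle\alpha,\lambda\rangle+2g-2+k\ge0$.

Otherwise $\eta$ lies in the nilradical of the minimal parabolic $P_\alpha$. Every section of the $\mathbf P^1$-bundle $F\times^BP_\alpha/B$ then gives a reduction with the first property. Since $2\rho-\alpha$ is a character of $P_\alpha$, maximality says that our section has the least self-intersection, which is $-\langle\alpha,\lambda\rangle$. By Riemann–Roch, a ruled surface over $C$ has a section of self-intersection at most $2g$. ∎

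**Lemma 2.** *The open substack $\mathrm{Bun}_G^{\le t}$ defined by $h^0(\operatorname{ad}E)\le t$ is of finite type. Its complement has codimension at least $t-O(g+1)$.*

*Proof.* Apply Lemma 1 with $\eta=0$ and $k=0$. The filtration of $\operatorname{ad}E$ by line bundles bounds $h^0(\operatorname{ad}E)$ from above, and $\chi(\mathfrak b_F)$ bounds it from below. We get $h^0(\operatorname{ad}E)=\langle2\rho,\lambda\rangle+O(g+1)$. So finitely many degrees $\lambda$ cover $\mathrm{Bun}_G^{\le t}$, and those with $\langle2\rho,\lambda\rangle\ge t-O(g+1)$ cover its complement. ∎

**Proposition 1.** *The locus in $\mathrm{Bun}_P^\beta$ where $\sigma$ is not $k$-free has codimension at least $d(\beta)/c-O(g+k+1)$.*

*Proof.* Suppose $H^1(\Theta_\sigma(-D))\ne0$. Serre duality gives a non-zero section $\eta$ of $\Theta_\sigma^*\otimes K_C(D)$. Through the Killing form, it is a nilpotent section of $\operatorname{ad}E\otimes K_C(D)$. Choose $F$ as in Lemma 1.

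Relative to $F$, the section $\sigma$ lies generically in a cell $BwP/P$, where $w$ is minimal in its coset. The covector $\eta$ vanishes on the image of $\mathfrak b_F$, so this cell is not the open one.

Choose a reduced expression $w=s_{i_1}\cdots s_{i_\ell}$. Let $Z$ be the corresponding Bott–Samelson variety, with boundary divisors $Z_1,\dots,Z_\ell$. The section $\sigma$ lifts to a section $\tilde\sigma$ of $F\times^BZ$, and the numbers $n_j=\tilde\sigma\cdot Z_j$ are non-negative.

The map $\mathfrak b_F\to\tilde\sigma^*T_Z$ is generically surjective, hence surjective on $H^1$. The stack of pairs $(F,\tilde\sigma)$ is therefore smooth at our point, of dimension $\chi(\tilde\sigma^*T_Z)-\chi(\mathfrak b_F)$. It maps representably to $\mathrm{Bun}_P^\beta$. Countably many such stacks cover the locus in question, so it suffices to bound from below the difference of dimensions. Up to $O(g+1)$, this difference is
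$$\kappa=\langle2\rho,\lambda\rangle+\deg\Theta_\sigma-\deg\tilde\sigma^*T_Z .$$

Put $\gamma_j=s_{i_\ell}\cdots s_{i_{j+1}}\alpha_{i_j}$. These are the positive roots that $w$ makes negative, and none is a root of the Levi factor. We use two standard formulas on $Z$ ([D], [BK, §2.2]). The line bundle associated with a weight $\mu$ has class $\sum\langle\mu,\gamma_j^\vee\rangle Z_j$, and
$$-K_Z=\sum_j(1+\langle\rho,\gamma_j^\vee\rangle)Z_j .$$
As $-K_X$ is associated with $\rho+w_P\rho$, we find
$$K_Z-K_X=\sum_j a_jZ_j,\qquad a_j=\langle\rho,w_P\gamma_j^\vee\rangle-1\ge0 .$$

These equalities hold $B$-equivariantly up to a character, which can be read at the fixed point $w$. The weights of the normal space to the cell at that point are the opposites of the roots in
$$\Phi=\{\alpha\in R^+:\ w^{-1}\alpha\text{ is positive and is not a root of the Levi factor}\}.$$
Hence
$$\kappa=\sum_ja_jn_j+\sum_{\alpha\in R^+\setminus\Phi}\langle\alpha,\lambda\rangle,
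\qquad
d_i=\sum_j\langle\varpi_i,\gamma_j^\vee\rangle n_j-\langle w\varpi_i,\lambda\rangle .$$

Since the cell is not open, $ww_P$ is not the longest element of the Weyl group. So $ww_P\alpha_i>0$ for some $i$, necessarily in $I$. For this $i$ we have three facts.

- If $a_j=0$, then $\gamma_j=w_P\alpha_{i'}$ with $i'\ne i$, so $\langle\varpi_i,\gamma_j^\vee\rangle=0$.
- The weight $\varpi_i-w\varpi_i=\sum_{j:\,i_j=i}s_{i_1}\cdots s_{i_{j-1}}\alpha_i$ is a sum of distinct roots of $R^+\setminus\Phi$.
- By Lemma 1, $\langle\varpi_i,\lambda\rangle$ and all $\langle\alpha,\lambda\rangle$ with $\alpha\in R^+$ are at least $-O(g+k+1)$.

Together they give $d_i\le c\,\kappa+O(g+k+1)$. ∎

A *quasi-section* of class $\beta$ is a collection of invertible subsheaves $\mathcal L_i\subset E\times^GV_i$, of degrees $-d_i$, satisfying the multihomogeneous equations of $X$. Quasi-sections form a closed subscheme of a product of Quot schemes, hence a projective scheme. A quasi-section amounts to a section of some class $\beta-\theta$, its *saturation*, together with effective divisors of degrees $\theta_i$, its *zeros*.

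**Corollary 1.** *Suppose $h^0(\operatorname{ad}E)\le t$. The quasi-sections of class $\beta$ whose saturation is not $k$-free form a constructible set of dimension at most $e(\beta)-d(\beta)/c+O(g+k+t+1)$.*

*Proof.* The zeros contribute $|\theta|=\sum\theta_i$ parameters, and $e(\beta-\theta)\le e(\beta)-2|\theta|$.

If $|\theta|\ge d(\beta)/2$, bound the dimension of the space of sections by
$$h^0(\Theta_\sigma)\le e(\beta-\theta)+h^1(\operatorname{ad}E).$$
Otherwise $d(\beta-\theta)\ge d(\beta)/2$, and we apply Proposition 1. Indeed, the space of sections modulo $\operatorname{Aut}E$ is a substack of $\mathrm{Bun}_P^{\beta-\theta}$, and $\dim\operatorname{Aut}E\le t$. ∎

## 2. Deforming the bundle

Let $\Lambda$ be a smooth variety carrying a family of the following data:

- a smooth projective curve $C_b$ of genus $g$, with distinct points $p_1,\dots,p_a$;
- a $G$-bundle $E_b$ with $h^0(\operatorname{ad}E_b)\le t$;
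- a section $\tau_b$ of $E_b/P$ over the divisor $D=\sum2p_j$.

Let $Q\to\Lambda$ be the projective family of quasi-sections of class $\beta$. Let $M\subset Q$ be the locally closed subscheme of true sections that extend $\tau_b$. Fix $k\ge2a$, and let $M'\subset M$ be the $k$-free locus. The map $\pi:M'\to\Lambda$ is smooth, of relative dimension $e'=e(\beta)-2na$.

**Lemma 3.** *Let $q\in Q$ have $k$-free saturation. In an analytic neighbourhood of $q$, the pair $(Q,M)$ is a product over $\Lambda$.*

*Proof.* The set $M$ is the difference of two closed subschemes of $Q$. The first is defined by asking that $\mathcal L_i|_D$ map into the line given by $\tau$, for all $i$. The second is the locus where zeros exist, defined by the Fitting ideal of the direct image of the finite zero scheme. It suffices to lift each vector field on $\Lambda$ to a vector field near $q$ that preserves both subschemes. The flows of the lifts of coordinate fields then give the product structure.

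After an étale base change, choose a section $o$ of the family of curves that avoids $D$ and the zeros of $q$. Work over $R=\mathcal O_{Q,q}$, with the universal quasi-section $\sigma$. Cover the curve by two affine open sets: $C_1=C\setminus o$, and a neighbourhood $C_2$ of $o$ that misses $D$ and the zeros. Put $C_{12}=C_1\cap C_2$.

A vector field on $\Lambda$ defines a deformation of $(C,p,E,\tau)$ over $R[\varepsilon]$. It is trivial on each affine open set; for $\tau$ this uses the surjectivity of $\mathfrak g\to T_xX$. So it is described by an infinitesimal automorphism $\xi$ of $(C_{12},E)$. We may modify $\xi$ by elements of $\Gamma(C_1,\operatorname{ad}E(-D))$ and of $\Gamma(C_2,\operatorname{ad}E)$.

Consider the cokernel of
$$\Gamma(C_1,\operatorname{ad}E(-D))\oplus\Gamma(C_2,\operatorname{ad}E)\longrightarrow\Gamma(C_{12},\Theta_\sigma).$$
It is a quotient of $H^1(C,\operatorname{ad}E(-D))$, hence a finite $R$-module. Its fibre at $q$ is $H^1(\Theta_{\bar q}(-D))=0$, where $\bar q$ is the saturation. By Nakayama's lemma the cokernel is zero.

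We may therefore assume that $\xi$ is tangent to $\sigma$. The constant deformations of $\sigma$ on $C_1$ and on $C_2$ then glue to a quasi-section over $R[\varepsilon]$, which is the required lift. This deformation is constant near $D$ and near the zeros, so it preserves both subschemes. ∎

**Definition.** A map to a manifold, possibly infinite-dimensional, is an *$N$-fibration* if the base has a basis of contractible open sets $O$ with the following property. The inclusion of any fibre over $O$ into the preimage of $O$ is an isomorphism on $H_i$ for $i\le N$.

For such a map and $j\le N$, the $j$-th higher direct image of $\Bbbk$ is locally constant. Its stalks are the groups $H^j$ of the fibres.

**Proposition 2.** *If $d(\beta)\ge c\,(g+k+t+N+1)$, then $\pi:M'\to\Lambda$ is an $N$-fibration.*

*Proof.* By Corollary 1, we may assume that in each fibre of $Q$ the points excluded from Lemma 3 lie in a closed set of dimension at most $\delta=e'-N-2$. In particular, the fibres of $M$ have dimension at most $e'$.

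Let $\Bbbk_M$ be the constant sheaf on $M$, extended by zero to $Q$. Base change to a smooth pointed curve mapping to $\Lambda$, and let $\phi$ be the vanishing cycle functor. The complex $\Bbbk_M[e'+1]$ lies in perverse degrees $\le0$. So does $\phi(\Bbbk_M)[e']$, because $\phi[-1]$ is perverse exact [Di, §5.2].

By Lemma 3, this complex is supported in dimension at most $\delta$. A complex in perverse degrees $\le0$ with such a projective support has no hypercohomology above degree $\delta$. Hence
$$\mathbf H^j(Q_b,\phi(\Bbbk_M))=0\qquad\text{for }j>2e'-N-2 .$$

Since $Q\to\Lambda$ is proper, the $j$-th direct image of $\Bbbk_M$ has bijective specialisation maps along all curves when $j\ge2e'-N$. It is constructible, so it is locally constant. In these degrees it equals $R^j\pi_!\Bbbk$, since $M\setminus M'$ has fibres of dimension at most $\delta$.

Let $O\subset\Lambda$ be a ball of real dimension $u$, and let $b\in O$. For $i\le N$, the Leray spectral sequence with compact supports shows that the Gysin map
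$$H_c^{2e'-i}(M'_b)\longrightarrow H_c^{2e'+u-i}(\pi^{-1}O)$$
is bijective. By Poincaré duality, this is the map induced by inclusion on $H_i$. ∎

## 3. Comparison with continuous sections

Let $\mathcal C\to S$ be a smooth projective family of curves of genus $g$ over a smooth variety. Let $J\to\mathcal C$ be the bundle of holomorphic $1$-jets. Its fibre at $p\in C_s$ consists of the pairs $(x,\varphi)$, with $x\in X$ and $\varphi:T_pC_s\to T_xX$ complex linear.

Let $\mathbf F$ be the complex manifold of pairs $(s,f)$, where $f:C_s\to X$ is $k$-free of class $\beta$. Let $\mathfrak F$ be the space of pairs consisting of $s\in S$ and a continuous section of $J$ over $C_s$ of class $\beta$. Taking $1$-jets gives a map $\mathbf F\to\mathfrak F$.

Let $U$ be an open subset, in the classical topology, of the fibre power $J^a$ over $S$. We write $\mathfrak F_U$ for the space of sections together with points $p_1,\dots,p_a$ at which their tuple of values lies in $U$. We define $\mathbf F_U$ in the same way.

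**Proposition 3.** *If $k\ge2a$ and $d(\beta)\ge c\,(g+k+N+1)$, then $\mathbf F_U\to\mathfrak F_U$ is $N$-acyclic for every $U$.*

*Proof.* THE CASE OF FIXED JETS. Fix a curve $C$, distinct points $p_j$, and a point $\tau$ of $J_p=\prod J_{p_j}$. We show that the map of fibres $\mathbf F_\tau\to\mathfrak F_\tau$ is an isomorphism on $H_i$ for $i\le N$.

Let $\mathcal A$ be the Hilbert space of $\mathfrak g$-valued $(0,1)$-forms on $C$ of Sobolev class $W^{2,2}$. Let $\mathcal M$ be the Hilbert manifold of $W^{3,2}$ maps $C\to X$ of class $\beta$. Each $A\in\mathcal A$ defines a holomorphic structure $E_A$ on the trivial $G$-bundle. Put
$$\mathcal U=\{(A,f)\in\mathcal A\times\mathcal M:\ \bar\partial f+A\cdot f=0\}.$$
Its fibre over $A$ is the space of holomorphic sections of $E_A/P$ of class $\beta$. Since $X$ is homogeneous, $\mathcal U\to\mathcal M$ is a bundle of affine spaces.

We use the usual slice theorem for $\bar\partial$-operators on a curve (compare [AB]). For $H=G$ or $P$, the space of such operators on an $H$-bundle is locally the product of a Hilbert ball and a smooth chart of $\mathrm{Bun}_H$, compatibly with the holomorphic bundles. Moreover, $\mathcal U$ is locally a product of an open subset of $\mathcal M$ with the space of operators on a fixed $P$-bundle. To see this, move nearby maps $f$ to a fixed one by gauge transformations.

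By Lemma 2, choose $t=O(g+N+1)$, with $t\ge\dim G$, so that the complement of $\mathrm{Bun}_G^{\le t}$ has codimension at least $N+3$. The corresponding open set $\mathcal A^\circ\subset\mathcal A$ contains $0$ and is $(N+1)$-connected.

Define $\mathcal U^\circ\subset\mathcal U$ by requiring that $A\in\mathcal A^\circ$ and that $f$ be $k$-free. Its complement comes from a closed substack of $\mathrm{Bun}_P^\beta$. This substack has codimension at least $N+3$, by Proposition 1 and the smoothness of $\mathrm{Bun}_P^\beta\to\mathrm{Bun}_G$ at free sections.

The holomorphic $1$-jet of a section $f$ of $E_A/P$ at a point is equivalent to the value of $(f,\partial f)$ there. So the map
$$\mathcal U^\circ\longrightarrow\mathcal A^\circ\times J_p$$
is locally the product of a Hilbert ball with a map as in Proposition 2. It is therefore an $N$-fibration.

Let $O\subset J_p$ be a ball containing $\tau$, and consider
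$$\mathbf F_\tau\longrightarrow\mathcal U^\circ_O\longrightarrow\mathcal U_O\longrightarrow\mathcal M_O\longrightarrow\mathfrak F_O .$$
Each arrow is an isomorphism on $H_i$ for $i\le N$:

- the first by the Leray spectral sequence, since $\mathcal A^\circ\times O$ is $(N+1)$-connected;
- the second by the codimension bound;
- the third because it is an affine bundle;
- the fourth, $f\mapsto(f,\partial f)$, because both spaces are restrictions to $O$ of fibrations over $J_p$ whose total spaces are equivalent to $\mathrm{Map}_\beta(C,X)$.

Since $\mathfrak F_\tau\simeq\mathfrak F_O$, the claim follows.

THE GENERAL CASE. Suppose first that $U$ lies over the configurations of distinct points. Then $\mathbf F_U\to U$ is an $N$-fibration, by Proposition 2 for the trivial bundle, and $\mathfrak F_U\to U$ is a fibre bundle. The first case and the Leray spectral sequences give the result.

For arbitrary $U$, stratify the fibre power $\mathcal C^a$ by its diagonals. Both spaces are topological submersions over $\mathcal C^a$. Over each stratum we are in the preceding situation, with at most $a$ points. Adding the strata one at a time and using the Gysin sequences proves the proposition. ∎

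# FROM MAPS TO SMOOTH CURVES

We now assume $n\ge3$. Let $\Sigma$ be a closed oriented real-analytic surface. We treat two situations together. In both, $Y$ is a bundle over $\Sigma$, and a *family* is a metrisable space $T$ with a continuously varying section $s_t$ of $Y$.

**(I)** Here $Y=J$, for a fixed complex structure on $\Sigma$. A point $p$ is *singular* for $s_t=(f_t,\varphi_t)$ if $\varphi_t(p)=0$.

**(II)** Here $Y=\Sigma\times X$, and the $s_t$ are immersions $f_t$ that vary continuously in the $C^1$ topology. A point $p$ is *singular* if $f_t(p)=f_t(q)$ for some $q\ne p$.

Let $T^\circ\subset T$ be the open set of parameters without singular points. For $U\subset Y^a$ open, define $T_U\subset T\times\Sigma^a$ as in Section 3. It is again a family.

**Definition.** A map of families $T\to T'$ is an *$(a,N)$-equivalence* if $T_U\to T'_U$ is $N$-acyclic for all $a'\le a$ and all open $U\subset Y^{a'}$.

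## 4. Removing singular points

Embed $\Sigma$ analytically in a Euclidean space, and fix an integer $m\ge1$. Let $\mathcal P_m$ be the space of non-negative measures on $\Sigma$ supported on at most $m$ points. The moments of degree at most $2m$ embed it as a closed cone in some $\mathbf R^L$. By polynomial interpolation, the measures with exactly $j$ atoms form a submanifold of dimension $3j$. It is locally parametrised by their positions and masses.

Define $\mathcal D(T)\subset T\times\mathcal P_m$ as the set of pairs $(t,\nu)$ such that:

- in case (I), $\nu$ is supported on the singular points of $t$;
- in case (II), $2\nu(\{p\})\le\nu\big(f_t^{-1}(f_t(p))\big)$ for every $p$.

This set is closed. That is clear in case (I). In case (II), let $(t_l,\nu_l)\to(t,\nu)$. For a small disc $O$ around $p$ and large $l$, the maps $f_{t_l}$ are injective on a fixed larger disc $O'$. Summing the inequalities over the atoms in $O$ gives
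$$\nu_l(O)\le\nu_l\big(f_{t_l}^{-1}(f_{t_l}(O))\setminus O'\big).$$
Let $l\to\infty$, and then shrink $O$ to $p$.

Now put
$$\mathbf S_i(T)=H_{i+L}\big(T\times\mathbf R^L,\ (T\times\mathbf R^L)\setminus\mathcal D(T)\big).$$
Since $\mathcal D(T^\circ)=T^\circ\times\{0\}$, there is a natural map $H_i(T^\circ)=\mathbf S_i(T^\circ)\to\mathbf S_i(T)$.

**Lemma 4.** *Let $T\to T'$ be an $(a+m,N+3m)$-equivalence, and let $U\subset Y^a$ be open. Then $\mathbf S_i(T_U)\to\mathbf S_i(T'_U)$ is bijective for $i<N$ and surjective for $i=N$.*

*Proof.* Filter $\mathcal D$ by the number $j$ of atoms. By excision, the Thom isomorphism and Mayer–Vietoris, it suffices to compare the groups
$$H_{i+3j}\big(T_U\times O,\ (T_U\times O)\setminus\mathcal D\big),$$
where $O$ is a small open subset of the $j$-th stratum of $\mathcal P_m$.

Each member of this pair is defined by an open condition on the masses and on the values of $s_t$ at $a+j$ points. In other words, it is the preimage of an open subset of $Y^{a+j}\times\mathbf R^j$. Such a subset is covered by products of open sets, and these are closed under finite intersections. The comparison map is therefore $(N+3m)$-acyclic on both members. ∎

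Call $T$ *transverse* if it is a finite-dimensional real-analytic manifold, the evaluation $T\times\Sigma\to Y$ is analytic, and the evaluation $T\to\prod Y_{p_j}$ at any $m+2$ distinct points is a submersion.

**Lemma 5.** *If $T$ is transverse, then $H_i(T^\circ)\to\mathbf S_i(T)$ is bijective for $i<m/2-1$.*

*Proof.* All dimensions here are real. Call a finite set $A\subset\Sigma$ *admissible* for $t$ if:

- in case (I), its points are singular; its *rank* is then $r=|A|$;
- in case (II), each non-empty fibre of $f_t|_A$ has at least two points; its *rank* is then $r=|A|-|f_t(A)|$.

In both cases $|A|\le2r$. Let $W_{j,r}\subset T\times\Sigma^j$ be the semianalytic set of ordered admissible sets of size $j$ and rank $r$. For $j\le m+2$, transversality and $n\ge3$ give
$$\dim W_{j,r}\le\dim T+2j-2nr\le\dim T-2r.\tag{1}$$

Consider the measures in the fibre $\mathcal D_t$ whose support is a given admissible set $A$. We claim that they form a space with no compactly supported cohomology above degree $r$. In case (I) this space is $\mathbf R_{>0}^r$. In case (II) it is a product over the fibres of $f_t|_A$. A fibre with $u$ points contributes a proper closed subset of $\mathbf R_{>0}^u$, and such a subset has $H_c^q=0$ for $q\ge u$. This proves the claim.

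Filter $\mathcal D_t$ by the size and rank of the support. If $H_c^q(\mathcal D_t)\ne0$, we obtain $j\le m$ and $r$ such that
$$W_{j,r}(t)\ne\varnothing,\qquad\dim W_{j,r}(t)\ge q-r.\tag{2}$$

Now let $t\notin T^\circ$. If $t$ has at most $m$ singular points, then $\mathcal D_t$ is a non-zero closed convex cone containing no line. So $H_c^*(\mathcal D_t)=0$.

Otherwise every admissible set of size at most $m$ can be enlarged to one of size $m+1$ or $m+2$. It suffices to add singular points one at a time, each with a partner if necessary. The rank does not decrease in this process. So if $H_c^q(\mathcal D_t)\ne0$, then (2) also holds for some $j\in\{m+1,m+2\}$, with $r\ge m/2$. By (1), the parameters $t$ for which this happens lie in a subanalytic set of dimension at most
$$\dim T-2r-(q-r)\le\dim T-m/2-q .$$

The Leray spectral sequence now gives $H_c^l(\mathcal D|_{T\setminus T^\circ})=0$ for $l>\dim T-m/2$. The same holds with coefficients in the orientation system of $T$. With those coefficients, duality identifies the map in the statement with
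$$H_c^{\dim T-i}(T^\circ)\longrightarrow H_c^{\dim T-i}(\mathcal D(T)).$$
The long exact sequence of the open subset $T^\circ\subset\mathcal D(T)$ concludes the proof. ∎

Call $T$ *full* if it is open in the product of a finite-dimensional analytic manifold with the space of all continuous sections in case (I), or of all smooth immersions in case (II).

**Lemma 6.** *The conclusion of Lemma 5 holds for full families.*

*Proof.* Embed $Y$ analytically over $\Sigma$ in some $\Sigma\times\mathbf R^u$. Take a fibrewise tubular neighbourhood, with its analytic retraction. Replace $T$ by the family of sections of this neighbourhood whose retractions belong to $T$. The new family deformation retracts fibrewise onto $T$, so neither group changes.

The new family is open in the product of a manifold with a vector space of maps $\Sigma\to\mathbf R^u$. Restricting to polynomial maps of degree at most $l$ gives families $T_l$, which are transverse for large $l$. Polynomial maps are dense. Hence the homology of any open subset is the direct limit of the homology of its intersections with these finite-dimensional pieces [Pa]. The same holds after multiplying by $\mathbf R^L$. We apply Lemma 5 to $T_l$ and pass to the limit. ∎

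If $T$ is transverse or full, so is each $T_U$. Lemmas 4, 5 and 6 therefore give the following.

**Proposition 4.** *Let $m=2N+4$. Let $T\to T'$ be an $(a+m,N+3m)$-equivalence, with $T$ transverse and $T'$ full. Then $T^\circ\to T'^\circ$ is an $(a,N)$-equivalence.*

## 5. Immersions, embeddings and the Hilbert scheme

Let $\mathrm{Imm}^\omega$ be the space of symplectic immersions $\Sigma\to X$ of class $\beta$. Let $\Gamma^\omega$ be the space of pairs $(f,\varphi)$, where $f$ is continuous of class $\beta$ and $\varphi:T\Sigma\to f^*TX$ is real linear with $\varphi^*\omega>0$. We use the parametric $C^0$-dense h-principle for symplectic immersions.

**Theorem** (Gromov [Gr, 3.4.2]; see also [EM, Chapter 16]). *Suppose $n\ge2$ and $\omega(\beta)>0$. Every map of pairs $(D^j,\partial D^j)\to(\Gamma^\omega,\mathrm{Imm}^\omega)$ can be deformed into $\mathrm{Imm}^\omega$, relative to the boundary. The deformation can be chosen to move the underlying maps $\Sigma\to X$ arbitrarily little in the $C^0$ topology.*

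The references state this for a fixed area form on $\Sigma$. To reduce to that case, rescale $\varphi$ so that $\int\varphi^*\omega=\omega(\beta)$, and apply Moser's theorem with parameters.

Because of the $C^0$ control, $\mathrm{Imm}^\omega_U\to\Gamma^\omega_U$ is a weak equivalence for every open $U\subset(\Sigma\times X)^a$.

**Application: proof of Theorem 2.** We prove a relative statement. For $\mathcal C\to S$ as in Section 3, consider the spaces of pairs $(s,f)$, with $f:C_s\to X$ of each of the six kinds in the theorem. We show that the three inclusions are $N$-acyclic when $d(\beta)\ge c\,(g+N+1)$, with $c$ independent of $S$.

It suffices to work over all sufficiently small open subsets $S'\subset S$. There we trivialise the family real-analytically as $S'\times\Sigma$. We identify the bundles $J$ with the one for a fixed fibre, by taking complex linear parts. Put
$$m_2=2N+4,\qquad N_1=N+3m_2,\qquad m_1=2N_1+4,\qquad k=2(m_1+m_2+2).$$
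All these numbers are $O(N+1)$.

By Proposition 3, the map $\mathbf F|_{S'}\to\mathfrak F|_{S'}$ is an $(m_1+m_2,\,N_1+3m_1)$-equivalence of families of type (I). Its target is full. Its source is transverse for $m=m_1$, because its members are $k$-free. Proposition 4 shows that
$$\mathbf F^\circ|_{S'}\longrightarrow\mathfrak F^\circ|_{S'}$$
is an $(m_2,N_1)$-equivalence. Here $\mathbf F^\circ$ consists of the $k$-free holomorphic immersions.

The non-zero complex linear maps $\mathbf C\to\mathbf C^n$ form a deformation retract of the $\omega$-positive real linear maps. The retraction scales the antilinear part to zero. So $\mathfrak F^\circ|_{S'}\to S'\times\Gamma^\omega$ is a homotopy equivalence over $S'\times\mathrm{Map}(\Sigma,X)$. By Gromov's theorem,
$$\mathbf F^\circ|_{S'}\longrightarrow S'\times\mathrm{Imm}^\omega$$
is then an $(m_2,N_1)$-equivalence of families of type (II). A second application of Proposition 4 shows that its restriction to embeddings is $N$-acyclic. This proves the three assertions for $k$-free maps.

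It remains to add the other holomorphic maps. By Corollary 1, for each curve they form a closed set of dimension at most $e(\beta)-N-2$. The relative scheme of morphisms therefore has fibres of the expected dimension. So it is a flat local complete intersection over $S$ [Ko, II.1.7].

On a local complete intersection, the constant sheaf shifted by the dimension is perverse [Di, §5.1]. Hence cohomology with supports in a closed subvariety vanishes in degrees below its complex codimension. Removing the maps that are not $k$-free is thus $N$-acyclic on every open subset, in particular on the immersions and on the embeddings. ∎

**Proof of Theorem 1.** Let $\mathfrak M_g$ be the stack of smooth curves of genus $g$, which is an Artin stack for $g\le1$. Choose a smooth surjection $S_0\to\mathfrak M_g$ from a smooth variety carrying a projective family. Let $S_r$ be the $(r+1)$-fold fibre power of $S_0$ over $\mathfrak M_g$. It is again a smooth scheme of finite type with a family of curves.

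Write $\mathrm{Emb}^{\rm hol}(S_r)\subset\mathrm{Emb}^\omega(S_r)$ for the spaces of pairs $(s,f)$ in which $f$ is a holomorphic, respectively symplectic, embedding. We have just shown that these inclusions are $N$-acyclic.

The spaces $\mathrm{Emb}^{\rm hol}(S_\bullet)$ form the Čech nerve of the smooth surjection
$$\mathrm{Emb}^{\rm hol}(S_0)\longrightarrow\mathbf{Hilb}_{g,\beta}(X).$$

Let $\mathbf{Symp}'$ be the space of symplectic surfaces of genus $g$ and class $\beta$, equipped with a complex structure that induces their orientation. It is a bundle over $\mathbf{Symp}_{g,\beta}(X)$ with contractible fibres. The spaces $\mathrm{Emb}^\omega(S_\bullet)$ form the Čech nerve of
$$\mathrm{Emb}^\omega(S_0)\longrightarrow\mathbf{Symp}'.$$
This map has local sections, because the family over $S_0$ is versal and uniformisation depends continuously on the complex structure [EE].

For a map with local sections, the homotopy colimit of the Čech nerve is weakly equivalent to the base [DI]. Homotopy colimits preserve $N$-acyclic maps. Hence $\mathbf{Hilb}_{g,\beta}(X)\to\mathbf{Symp}'$ is $N$-acyclic, and the theorem follows. ∎

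**Remarks.** (i) For $d(\beta)\ge c\,(g+1)$, the proof also gives the analogue in genus $g$ of the theorem of [P]. By Proposition 3, the $k$-free maps from any curve form a non-empty connected manifold. It is dense in the scheme of morphisms, and by (1) its general member is an embedding. So $\mathbf{Hilb}_{g,\beta}(X)$ is non-empty and irreducible, of dimension $c_1(X)\cdot\beta+(n-3)(1-g)$.

(ii) The hypothesis $n\ge3$ is needed for inequality (1) in case (II). It excludes exactly $\mathbf P^1$, $\mathbf P^2$ and $\mathbf P^1\times\mathbf P^1$. On these varieties, both spaces in Theorem 1 are empty once $d(\beta)$ is large compared with $g$.
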